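\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks,linkcolor=blue]{hyperref}
\setlist{noitemsep}
\numberwithin{equation}{section}
\newtheorem{thrm}{Theorem}
\newtheorem{lemm}{Lemma}[section]
\newtheorem{prop}[lemm]{Proposition}
\newtheorem{corr}[lemm]{Corollary}
\theoremstyle{definition}
\newtheorem{deef}{Definition}[section]
\newtheorem{remk}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\me}{\mathrm{e}}
\newcommand{\wick}[1]{{:}#1{:}}
\newcommand{\ank}[1]{\langle #1\rangle}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Sewing along Lines and Nelson's Markov Property for $P(\phi)_2$,\\
with application to the Classification of Phases}
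\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every Gibbs measure of the $P(\phi)_2$ model on the plane has Nelson's Markov property across every straight line. This holds for any polynomial of degree at least four which is bounded below, at any coupling and in any phase, critical points included. We assume no symmetry and no growth condition on the measure. We also show that every Gibbs measure is Euclidean invariant and reflection positive, and that the pure phases are totally ordered and labelled by their magnetisation. We sew infinite strips by conditioning, in a way that resembles Lin's sewing of surfaces along circles. The sewn field solves a local stochastic control problem, and we show that two solutions of this problem cannot cross. This takes the place of the Perron--Frobenius theorem, which fails in infinite volume.
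\end{abstract}

\tableofcontents

\section{Introduction}

In 1973 Nelson \cite{Nel} showed how to obtain a relativistic quantum field from a Euclidean invariant random field with a Markov property: given the field on a hyperplane, the two half-spaces should be independent. The Hilbert space is then the $L^2$ space of the time-zero field, and $\me^{-tH}$ is the transition operator of a Markov process. The free field has this property. For the interacting $P(\phi)_2$ models in infinite volume it was left open \cite{Sim}, and the theory proceeded with the weaker axiom of reflection positivity \cite{OS}.

The difficulty lies at infinity. A Gibbs measure is Markov across closed curves by definition, but across a line the two sides might still share information through their tails. On the lattice this does happen for some extremal Gibbs measures \cite{Isr}. In the continuum the global Markov property was proved for weak trigonometric interactions \cite{AH} and for exponential ones \cite{Zeg}, and then for weakly coupled $\phi^4_2$ by Albeverio, H{\o}egh-Krohn and Zegarli\'nski \cite{AHZ}. These proofs rest on a strong form of uniqueness of the Gibbs measure. However, $P(\phi)_2$ models have phase transitions \cite{GJS}, and many phases can coexist \cite{Imb}. To our knowledge the problem has remained open for general $P$. So has the question whether an arbitrary Gibbs measure is a quantum field theory at all, that is, whether it is Euclidean invariant and reflection positive.

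Lin \cite{Lin} proved Segal's sewing axiom for $P(\phi)_2$ on compact surfaces. The idea is that sewing is conditioning: one samples the field on a circle and then samples the two sides given these values, and the \textbf{locality} of the interaction ensures that the result is the right measure. The Perron--Frobenius theorem for the transfer operator then singles out one Gibbs state on a periodic surface. Our proof includes a similar operation along infinite lines. Here there is no amplitude to work with, and no Perron--Frobenius theorem. The following example shows what can be used instead.

\subsection{Example of the Anharmonic Oscillator and its Optimal Drift}

Let $\lambda_0$ be the lowest eigenvalue of $\frac12(-\partial_q^2+q^2-1)+P(q)$, and write the positive eigenfunction as $\me^{-q^2/2-v(q)}$. Then $\frac12v''-qv'-\frac12v'^2+P=\lambda_0$. Let $\xi$ be a white noise on the line and $X$ the stationary solution of $\dot X+X=\xi$. Consider a stationary process $\phi=X+Z$, where $Z$ does not anticipate the noise, and put $u=\dot Z+Z$. Given enough integrability, It\^o's formula for $v(\phi)$ yields the classical identity (see \cite{Hol})
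\begin{equation}\label{eq-toy}
\E\big[\tfrac12\dot Z^2+\tfrac12Z^2+P(X+Z)\big]=\lambda_0+\tfrac12\E\big[(u+v'(\phi))^2\big].
\end{equation}
Hence the left side is minimal exactly when $u=-v'(\phi)$, and then $\phi$ is a Markov process.

This argument used the positive eigenfunction, which has no counterpart on the plane. But the left side of \eqref{eq-toy} has two properties which do not refer to it. Firstly, if we cut $\phi$ into time intervals and sew them together again, conditionally independently given the endpoints, the cost does not change. Secondly, if $Z_1,Z_2$ are driven by the same noise, then $\max(Z_1,Z_2)$ and $\min(Z_1,Z_2)$ have the same total cost as $Z_1$ and $Z_2$. By the second property minimisers cannot cross, so a minimiser is determined by its mean. By the first, it then coincides with its sewn version, and so it is Markov. We shall carry this out in two dimensions.

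\subsection{Main Results}

Fix a real polynomial $P$ of degree $2n\ge4$ with positive leading coefficient. Let $\mu_0$ be the Gaussian Free Field on $\R^2$ with covariance $(1-\Delta)^{-1}$; other masses reduce to this one by scaling. For an open set $O$, let $\F_O$ be generated by the $\phi(f)$, $f\in C_c^\infty(O)$. Write $U_\chi=\int\chi\,\wick{P(\phi)}$ and $U_B=U_{1_B}$.

\begin{deef}\label{def-gibbs}
Let $B$ be an open disc. A probability measure is \textsf{Gibbs in $B$} if it equals $\me^{-U_B}\psi\,\mu_0$ with $\psi\ge0$ measurable for $\F_{\R^2\setminus\overline B}$. A probability measure on $\mathcal D'(\R^2)$ is a \textsf{Gibbs measure} if, for every disc $B$, it agrees on $\F_B$ with a measure which is Gibbs in $B$. A \textsf{pure phase} is an extreme Gibbs measure.
\end{deef}

These are the DLR equations in the form given by Guerra, Rosen and Simon \cite[Section VII]{GRS}. Gibbs measures exist for every $P$ \cite{FS}. We use one general fact about them, due to R\"ockner \cite{Roc}: they are given by a specification, so that each is a mixture of pure phases, and pure phases are trivial on the tail $\sigma$-algebra.

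We prove three theorems. The first two are deduced from the third. We write points as $z=(t,x)$ and denote by $\phi_t$ the restriction of $\phi$ to the line at time $t$.

\begin{thrm}[Nelson's Markov property]\label{thm-markov}
Let $\mu$ be any Gibbs measure.
\begin{enumerate}[(i)]
\item $\mu$ is invariant under all Euclidean motions, reflections included.
\item Under $\mu$, $(\phi_t)_{t\ge0}$ and $(\phi_t)_{t\le0}$ are conditionally independent given $\phi_0$. By (i) the same holds for every straight line.
\item $\mu$ satisfies the Osterwalder--Schrader axioms, with clustering if it is a pure phase. The physical Hilbert space is $L^2(\sigma)$, where $\sigma$ is the law of $\phi_0$, and $\me^{-tH}F=\E[F(\phi_t)\mid\phi_0]$. In particular the vacuum is cyclic for the time-zero fields.
\end{enumerate}
\end{thrm}

\begin{thrm}[classification of phases]\label{thm-phases}
A pure phase is determined by its magnetisation $m=\E[\phi(z)]$. Two pure phases with $m_1>m_2$ can be coupled so that $\phi_1-\phi_2$ is a function, positive almost everywhere. Every pure phase is the law of a translation equivariant function of white noise.
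\end{thrm}

To state the third theorem, let $\xi$ be a white noise on $\R^2$ and
\begin{equation}\label{eq-X}
\omega=(1-\partial_x^2)^{1/2},\qquad L=\partial_t+\omega,\qquad X=L^{-1}\xi .
\end{equation}
Then $X$ has law $\mu_0$. For a stationary random function $Z$ which does not anticipate $\xi$ in the time direction, we define the \textsf{cost} per unit area
\begin{equation}\label{eq-cost}
\cE(Z)=\E\big[\tfrac12|\nabla Z|^2+\tfrac12Z^2+\wick{P(X+Z)}\big].
\end{equation}
The precise class of $Z$ is given in definition \ref{def-stat}.

\begin{thrm}[variational principle]\label{thm-var}~
\begin{enumerate}[(i)]
\item Every Gibbs measure is translation invariant.
\item Every Gibbs measure is the law of $X+Z$ for a minimiser $Z$ of $\cE$.
\item Let $Z_1,Z_2$ be minimisers which are jointly stationary and adapted to a common filtration of the same noise. Then, almost surely, one of $Z_1>Z_2$, $Z_1<Z_2$, $Z_1=Z_2$ holds almost everywhere on $\R^2$.
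\end{enumerate}
\end{thrm}

\begin{remk}
We treat straight lines, which is the case used in Nelson's reconstruction. We do not treat general unbounded curves, which are included in \cite{AHZ} at weak coupling. Nor do we bound the number of pure phases. The assumption $2n\ge4$ is needed: the free field has non-invariant Gibbs measures, obtained by adding solutions of $\Delta h=h$.
\end{remk}

\subsection{Main Novelties, Comments, Organisation}

The closest earlier results are those of \cite{AHZ}, described above, and those of Fr\"ohlich and Simon \cite{FS}. The latter construct, for every $P$, two Osterwalder--Schrader states of extreme magnetisation, and show that they agree when the pressure is differentiable in the external field. More recent uniqueness results, such as \cite{BDW}, concern the single-phase region. Theorems \ref{thm-markov} and \ref{thm-phases} cover all Gibbs measures at all values of the parameters. There are \textbf{three main novelties} in the proofs.

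Firstly, we use a cost which is local in space-time. The representation of a measure by an optimal drift is due to F\"ollmer \cite{Fol}, and it was brought into constructive field theory by Barashkov and Gubinelli \cite{BG1,BG2}. Their drift is indexed by scales. Ours is indexed by Euclidean time, and this makes the cost an integral of $|\nabla Z|^2$ and of functions of $Z$. It also gives bounds independent of the boundary condition, in the spirit of \cite{MW}.

Secondly, although $\phi$ is only a distribution, the difference of two fields driven by the same noise is a function. We can therefore use the maximum and minimum of two minimisers, as Moser does for deterministic problems \cite{Mos2}, together with his logarithmic test function \cite{Mos1}. On the lattice, Sheffield's cluster swapping \cite{She} plays a similar role. Entropy arguments for the global Markov property of lattice systems appear in \cite{GKS}.

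Thirdly, theorem \ref{thm-var} (i) is a counterpart of the translation invariance proved by Aizenman and Higuchi for the Ising model \cite{Aiz,Hig}. We follow the relative entropy method of Fr\"ohlich and Pfister \cite{FP}, which compares a state with two opposite slow deformations of it. That method does not apply directly, since deforming the free field by a non-conformal map produces a singular measure. We deform the noise and the shift $Z$ separately.

\paragraph{Organisation.} Section \ref{sec-gauss} sets up causal shifts and their Wick powers. Section \ref{sec-local} derives a comparison principle and a priori bounds from the locality of the interaction. Section \ref{sec-trans} proves theorem \ref{thm-var} (i). Section \ref{sec-opt} proves the rest of theorem \ref{thm-var}, and theorem \ref{thm-phases}. Section \ref{sec-sew} carries out the sewing and proves theorem \ref{thm-markov}.

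\subsection{Notations}

\noindent $B_R=$ open disc of radius $R$ centred at the origin;

\noindent $H(\nu'|\nu)=$ relative entropy;

\noindent $\|Z\|_{H^1}^2=\int(|\nabla Z|^2+Z^2)$, and $e_Z(Q)=\E\int_Q(|\nabla Z|^2+Z^{2n})$ for a random function $Z$;

\noindent $\delta_hZ=Z(\cdot+h)-Z$;

\noindent $\eta=$ a smooth radial probability density supported in $B_1$, and $\eta_\varepsilon=\varepsilon^{-2}\eta(\cdot/\varepsilon)$;

\noindent $\phi^\varepsilon=$ mollification of $\phi$ at scale $\varepsilon$ in the variable $x$ only;

\noindent $C,c=$ positive constants which depend only on $P$, unless stated otherwise.

\section{Gaussian Fields and Causal Shifts}\label{sec-gauss}

In this section we write measures close to $\mu_0$ as laws of $X+Z$, and we estimate the interaction of such a field in terms of $e_Z$.

\subsection{The Free Field as a Function of White Noise}

The symbol of $L$ has squared modulus $1+|k|^2$. Thus $L$ is a bijection of $\mathcal S'(\R^2)$ and an isometry from $H^1$ onto $L^2$. Its inverse is convolution with the kernel of $\me^{-t\omega}$, namely $g(z)=1_{t>0}\,tK_1(|z|)/(\pi|z|)$, where $K_1$ is the modified Bessel function. We have
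\begin{equation}\label{eq-g}
|\partial_x^kg(z)|\le C|z|^{-1-k}\me^{-|z|/2}\quad(k\le2),\qquad |\nabla g(z)|\le C\me^{-|z|/2}\quad(|z|\ge1).
\end{equation}
Both $L$ and $L^{-1}$ are causal: the output before time $t$ depends only on the input before time $t$.

\begin{deef}
A \textsf{causal pair} $(\xi,Z)$ consists of a white noise $\xi$ and a random $Z\in H^1_{\rm loc}(\R^2)$ on a space with a filtration $(\mathcal A_t)_{t\in\R}$. We require that the restrictions of $\xi$ and $Z$ to times before $t$ be $\mathcal A_t$-measurable, and that the restriction of $\xi$ to times after $t$ be independent of $\mathcal A_t$. We always write $X=L^{-1}\xi$ and $\phi=X+Z$.
\end{deef}

\begin{prop}[F\"ollmer]\label{prop-foll}~
\begin{enumerate}[(i)]
\item If $\nu$ is the law of $X+Z$ for a causal pair, then $H(\nu|\mu_0)\le\frac12\E\|Z\|_{H^1}^2$.
\item If $\nu=\rho\mu_0$ is a probability measure with $\rho\in L^p(\mu_0)$ for all $p<\infty$, there is a causal pair for which equality holds, and $\|Z\|_{H^1}$ has all moments. We call it the \textsf{optimal pair} of $\nu$.
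\end{enumerate}
\end{prop}

See appendix \ref{app}. The next lemma is the coupling of Yamada and Watanabe \cite{YW}.

\begin{lemm}[joining]\label{lem-join}
Given two causal pairs, realise them with the same noise $\xi$, with $Z_1$ and $Z_2$ conditionally independent given $\xi$. Then both are causal for the filtration generated by $(\xi,Z_1,Z_2)$. If both pairs are stationary, so is the triple.
\end{lemm}

\begin{proof}
Causality of $(\xi,Z_i)$ implies that the conditional law, given $\xi$, of $Z_i$ before time $t$ depends only on $\xi$ before time $t$. The product of these two conditional laws has the same property. Hence $\xi$ after time $t$ is independent of the triple before time $t$. The construction commutes with translations.
\end{proof}

\subsection{Wick Powers of a Shifted Field}

Put $\alpha=1/(2n)$ and $1/r=1-1/(8n)$. Let $Q$ be a square of side at most $2$. For a random function $Y$ supported in $Q$ and a random distribution $A$, put
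\[
\|Y\|_*=\|Y\|_{r}+\sup_{|h|\le1}|h|^{-\alpha}\|\delta_hY\|_{r},\qquad
[A]_Q=\sup_{\varepsilon\le1}\ \sup_{\operatorname{dist}(z,Q)\le1}\varepsilon^{\alpha/2}\,\E\big[|A*\eta_\varepsilon(z)|^{8n}\big]^{1/8n}.
\]
Here and below, $\|\cdot\|_p$ is the $L^p$ norm for the product of the probability measure and Lebesgue measure.

\begin{lemm}\label{lem-prod}~
\begin{enumerate}[(i)]
\item The pairing $\ank{A,Y}=\lim_{\varepsilon\to0}A(\eta_\varepsilon*\eta_\varepsilon*Y)$ exists, and $\E|\ank{A,Y}|\le C[A]_Q\|Y\|_*$.
\item Suppose that, for all $f$ supported within distance $2$ of $Q$, $A(f)$ lies in a Wiener chaos of order at most $2n$ and
\[
\E A(f)^2\le\beta^2\iint|f(z)||f(z')|\big(1+\big|\log|z-z'|\big|\big)^{2n}\dd z\,\dd z' .
\]
Then $[A]_Q\le C\beta$. In particular $[\wick{X^j}]_Q\le C$ for $j\le2n$.
\item Let $q$ be a polynomial of degree at most $2n-1$, let $\chi$ be Lipschitz and supported in $Q$, and let $e=e_{Z_1}(Q)+e_{Z_2}(Q)$. Then
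\[
\|\chi\,q(Z_1,Z_2)\|_*\le C_q\|\chi\|_{\rm Lip}(1+e)^{1-1/(4n)} .
\]
This remains true if $r$ is replaced by the larger exponent $4n/(4n-1)$.
\end{enumerate}
\end{lemm}

\begin{proof}
(i) Take $\varepsilon=2^{-i}$ and use
$\eta_{\varepsilon/2}*\eta_{\varepsilon/2}-\eta_\varepsilon*\eta_\varepsilon=(\eta_{\varepsilon/2}+\eta_\varepsilon)*(\eta_{\varepsilon/2}-\eta_\varepsilon)$.
Let the first factor act on $A$ and the second on $Y$. By H\"older's inequality the $i$-th term of the telescoping series is at most $C\varepsilon^{-\alpha/2}[A]_Q\,\varepsilon^\alpha\|Y\|_*$ in $L^1$, and this is summable.

(ii) The second moment of $A*\eta_\varepsilon(z)$ is at most $C\beta^2(1+|\log\varepsilon|)^{2n}$. All moments are comparable on a fixed chaos \cite[Theorem 5.10]{Jan}.

(iii) On $Q\cap(Q-h)$ we have $\|\delta_hZ_i\|_2\le|h|e^{1/2}$ and $\|\delta_hZ_i\|_{2n}\le2e^{1/2n}$. Hence $\|\delta_hZ_i\|_p\le C|h|^\alpha e^{1/p}$ for $1/p=\alpha/2+(1-\alpha)/(2n)$. Now
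\[
|\delta_hq|\le C_qM^{2n-2}(|\delta_hZ_1|+|\delta_hZ_2|),
\]
where $M$ is $1$ plus the sum of the $|Z_i|$ at the two points. Apply H\"older's inequality, noting that $(2n-2)/(2n)+1/p\le1-1/(4n)$. The remaining terms are bounded by $\|\chi\|_{\rm Lip}|h||q|$, with $q$ evaluated at a point of $Q$.
\end{proof}

The Wick binomial formula gives $\wick{P(X^\varepsilon+Z^\varepsilon)}=\sum_j\wick{(X^\varepsilon)^j}P^{(j)}(Z^\varepsilon)/j!$. Let $\chi$ be Lipschitz with compact support, and suppose that $e_Z$ is finite near this support. Using a partition of unity and dominated convergence in the series of lemma \ref{lem-prod} (i), we obtain
\begin{equation}\label{eq-U}
U_\chi(X+Z):=\lim_{\varepsilon\to0}\int\chi\,\wick{P(\phi^\varepsilon)}=\int\chi P(Z)+\sum_{j=1}^{2n}\frac1{j!}\ank{\wick{X^j},\chi P^{(j)}(Z)},
\end{equation}
with convergence in $L^1$. If the law of $\phi$ is locally absolutely continuous with respect to $\mu_0$, this is the usual random variable $U_\chi$ evaluated at $\phi$. We put
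\[
\cE_\chi(Z)=\E\Big[\tfrac12\int\chi(|\nabla Z|^2+Z^2)+U_\chi(X+Z)\Big].
\]

\section{Locality and Bounds Independent of the Boundary Condition}\label{sec-local}

We use three standard facts \cite{Sim}. The field $\mu_0$ is Markov across circles. For $0\le\chi\le1$ of bounded support, $\me^{-U_\chi}\in L^p(\mu_0)$ for all $p<\infty$. Finally the interaction is \textsf{local}: $U_\chi$ is additive in $\chi$, and it is $\F_O$-measurable if $\chi$ vanishes almost everywhere outside $O$. See \cite[Section 5.4]{Lin} for a detailed treatment of locality.

\subsection{The Comparison Principle}

Let $\N(B)$ be the set of measures which are Gibbs in $B$ and whose density lies in every $L^p(\mu_0)$, $p<\infty$.

\begin{lemm}\label{lem-approx}~
\begin{enumerate}[(i)]
\item On $\F_B$, every Gibbs measure is a limit in total variation of elements of $\N(B)$.
\item If $\rho\mu_0\in\N(B)$ and $B'\subset B$ is a disc, then $\E_{\mu_0}[\rho|\F_{B'}]\,\mu_0\in\N(B')$.
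\end{enumerate}
\end{lemm}

\begin{proof}
For (i), replace $\psi$ by $\min(\psi,k)$, normalise, and let $k\to\infty$. For (ii), locality gives $\rho=\me^{-U_{B'}}\psi'$ with $\psi'$ measurable outside $B'$. By the Markov property of $\mu_0$, $\E_{\mu_0}[\psi'|\F_{B'}]$ is again measurable outside $B'$.
\end{proof}

\begin{lemm}[comparison]\label{lem-comp}
Let $\nu\in\N(B)$ have optimal pair $(\xi,Z)$. Let $K\subset B$ be compact, and let $\chi\in C_c^\infty(B)$ equal $1$ near $K$. Let $(\xi',Z')$ be a causal pair on the same space such that $\E\|Z'\|_{H^1}^2+\E\int_BZ'^{2n}<\infty$ and $\phi'=\phi$ outside $K$. Then the law $\nu'$ of $\phi'$ satisfies
\begin{equation}\label{eq-comp}
0\le H(\nu'|\nu)\le\E\big[\tfrac12\|Z'\|_{H^1}^2+U_\chi(\phi')\big]-\E\big[\tfrac12\|Z\|_{H^1}^2+U_\chi(\phi)\big].
\end{equation}
\end{lemm}

\begin{proof}
Write $\nu=\rho\mu_0$. By locality, $\log\rho+U_\chi$ is $\F_{\R^2\setminus K}$-measurable. It is integrable under $\nu$, so it has the same integral under $\nu'$, namely $H(\nu|\mu_0)+\nu(U_\chi)$. Hence
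\[
H(\nu'|\nu)=H(\nu'|\mu_0)-\nu'(\log\rho)=H(\nu'|\mu_0)+\nu'(U_\chi)-H(\nu|\mu_0)-\nu(U_\chi).
\]
Now apply both parts of proposition \ref{prop-foll}.
\end{proof}

\subsection{The Universal Bound}

\begin{prop}\label{prop-univ}
Let $(\xi,Z)$ be the optimal pair of $\nu\in\N(B)$. Then $e_Z(Q)\le C$ for every unit square $Q$ at distance at least $2$ from the complement of $B$. The constant does not depend on $B$ or $\nu$.
\end{prop}

\begin{proof}
Let $Q_s$ be the concentric square of side $s\in[1,2]$, and put $e(s)=e_Z(Q_s)$. This is finite, by proposition \ref{prop-foll} (ii) and Sobolev's inequality. For $s<s'$ choose $0\le\zeta\le1$, equal to $1$ on $Q_s$ and supported in $Q_{s'}$, with $|\nabla\zeta|\le C/(s'-s)$. Apply \eqref{eq-comp} with $\xi'=\xi$ and $Z'=(1-\zeta)Z$, and expand by \eqref{eq-U}.

The gain in $|\nabla Z|^2$ and $Z^{2n}$ is at least $c\,e(s)$. The other terms are, up to constants, the expectations of
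\[
\int(1-\zeta)Z\,\nabla Z\cdot\nabla\zeta,\qquad\int Z^2|\nabla\zeta|^2,\qquad
\ank{\wick{X^j},(1-(1-\zeta)^k)Z^k}\quad(j\ge0,\ k\le2n-1).
\]
We bound the first two by H\"older's inequality, using $n\ge2$, and the last by lemma \ref{lem-prod}. This gives
\[
e(s)\le C(s'-s)^{-2}(1+e(s'))^{\gamma},\qquad\gamma=1-1/(4n).
\]
Thus $y_i=\log(1+e(2-2^{-i}))$ satisfies $y_i\le C(i+1)+\gamma y_{i+1}$. Since the sequence $(y_i)$ is bounded, $y_0\le C\sum_i(i+1)\gamma^i$.
\end{proof}

\begin{corr}\label{cor-temp}
Let $\mu$ be a Gibbs measure.
\begin{enumerate}[(i)]
\item For $N\ge1$, $\mu$ is on $\F_{B_N}$ a limit in total variation of measures $\nu\in\N(B_N)$ with $H(\nu|\mu_0)\le CN^2$.
\item For $f\in C_c^\infty(\R^2)$ put $|f|_\sharp=\sum_Q\sup_Q|f|$, the sum being over the unit squares of $\mathbb Z^2$. If $|f|_\sharp\le1$, then $\mu(\me^{\phi(f)})\le C$.
\end{enumerate}
\end{corr}

\begin{proof}
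(i) Approximate $\mu$ by an element of $\N(B_{N+5})$ with optimal pair $(\xi,Z)$, and let $\nu$ be obtained from it by lemma \ref{lem-approx} (ii). Let $\zeta$ be a cutoff equal to $1$ on $B_N$ and supported in $B_{N+1}$. The density of $\nu$ is $\F_{B_N}$-measurable, and $\nu$ agrees on $\F_{B_N}$ with the law of $X+\zeta Z$. Hence $H(\nu|\mu_0)\le\frac12\E\|\zeta Z\|_{H^1}^2\le CN^2$.

(ii) Let $\nu\in\N(B)$ with $B$ large, and let $\nu_s$ be proportional to $\me^{s\phi(f)}\nu$, $0\le s\le1$. Lemma \ref{lem-comp} holds for $\nu_s$ with $U_\chi$ replaced by $U_\chi-s\phi(\chi f)$. This adds a term at most $\E\int\zeta|Z|$ in the proof of proposition \ref{prop-univ}, so the same bound holds. Therefore
\[
\partial_s\log\nu(\me^{s\phi(f)})=\nu_s(\phi(f))=\E\int fZ\le C|f|_\sharp .
\]
Integrate in $s$, and let $\nu$ tend to $\mu$ on $\F_B$.
\end{proof}

\section{Translation Invariance}\label{sec-trans}

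We prove theorem \ref{thm-var} (i). The set of Gibbs measures is stable under rotations, so it suffices to consider the translation by a vector $(0,a)$. Fix $a$ and $R\ge1$; constants in this section may depend on them. Let $N$ be large, and let $\nu\in\N(B_N)$ satisfy $H(\nu|\mu_0)\le CN^2$, with optimal pair $(\xi,Z)$.

\subsection{Deforming the Noise}

Choose a smooth function $\tau$, equal to $a$ on $B_R$ and supported in $B_{N/4}$, such that
\[
|\nabla\tau(z)|\le\beta(z):=\frac{C}{(1+|z|)\log N}.
\]
It is obtained by smoothing an affine function of $\log|z|$. For $N$ large we have $\beta\le1/4$, and
\begin{equation}\label{eq-beta}
\int_{B_N}\beta^2\le\frac C{\log N},\qquad\beta(z')\le\beta(z)(1+|z-z'|).
\end{equation}
For $|s|\le1$ put $\Phi_s(t,x)=(t,x+s\tau(t,x))$ and $J_s=1+s\partial_x\tau$. The map $f\mapsto J_s^{1/2}f\circ\Phi_s$ is unitary on $L^2(\R^2)$ and acts at fixed time. Hence
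\[
\xi_s(f)=\xi(J_s^{1/2}f\circ\Phi_s),\qquad Z_s=Z\circ\Phi_s^{-1}
\]
define a causal pair for the same filtration. Put $X_s=L^{-1}\xi_s$. In this section only, the subscript $s$ refers to the deformation and not to time. We pull the Wick powers back by setting
\[
A^j_s(f)=\wick{X_s^j}(f\circ\Phi_s^{-1}).
\]

\begin{lemm}\label{lem-second}
Let $Q$ be a square of side at most $2$, centred at $z_Q$. For $1\le j\le2n$,
\[
[A^j_1+A^j_{-1}-2A^j_0]_Q\le C\beta(z_Q)^2 .
\]
Moreover $\E|A^1_1(f)-A^1_0(f)|^2\le C_f(\log N)^{-2}$ for each $f\in C_c^\infty(\R^2)$.
\end{lemm}

\begin{proof}
By \eqref{eq-chaos} and a change of variables, $A^j_s(f)$ is the $j$-fold Wiener integral against $\xi$ of the kernel
\[
\int f(z)J_s(z)\prod_{i=1}^jg_s(z,z_i)\,\dd z,\qquad g_s(z,z')=g(\Phi_sz-\Phi_sz')J_s(z')^{1/2}.
\]
We have $|\Phi_sz-\Phi_sz'|\ge\frac34|z-z'|$. Each $s$-derivative which falls on $g$ produces $\partial_x$ and a factor $\tau(z)-\tau(z')$. By \eqref{eq-beta} this factor is at most $\beta(z)|z-z'|(1+|z-z'|)$. So \eqref{eq-g} gives
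\[
|\partial_s^kg_s(z,z')|\le C\beta(z)^k\kappa(z-z')\quad(k\le2),\qquad\kappa(z)=|z|^{-1}\me^{-|z|/4}.
\]
By Leibniz's rule and Taylor's formula, the kernel of the second difference is at most
\[
C\int|f(z)|\beta(z)^2\prod_{i=1}^j\kappa(z-z_i)\,\dd z .
\]
Since $\kappa*\kappa(z)\le C(1+|\log|z||)$, the Wiener isometry and lemma \ref{lem-prod} (ii) give the first bound. The second follows in the same way with one derivative.
\end{proof}

\subsection{The Entropy Estimate}

Let $\chi$ be a cutoff equal to $1$ on $B_{N/2+2}$ and supported in $B_{N/2+3}$, with bounded gradient. Put
\[
W(s)=\E\big[\tfrac12\|Z_s\|_{H^1}^2+U_\chi(X_s+Z_s)\big].
\]

\begin{lemm}\label{lem-W}
$W(1)+W(-1)-2W(0)\le C/\log N$.
\end{lemm}

\begin{proof}
Change variables by $\Phi_s$, noting that $\chi\circ\Phi_s=\chi$. The terms $Z^2$ and $\chi P(Z)$ are multiplied by $J_s$, which is affine in $s$, so they do not contribute. The gradient term becomes $\frac12J_s|(D\Phi_s)^{-T}\nabla Z|^2$. Its second difference is at most $C\beta^2|\nabla Z|^2$, and it vanishes outside $B_{N/4}$. The remaining terms of \eqref{eq-U} contribute
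\[
\sum_{j\ge1}\frac1{j!}\,\E\ank{A^j_1+A^j_{-1}-2A^j_0,\ \chi P^{(j)}(Z)} .
\]
Insert a partition of unity at unit scale. By lemmas \ref{lem-prod} and \ref{lem-second} and proposition \ref{prop-univ}, each square contributes at most $C\beta(z_Q)^2$. Sum using \eqref{eq-beta}.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm-var} (i)]
Since $L^{-1}$ is not local, $X_s$ differs slightly from $X$ far away, and we correct for this. Let $\zeta$ vanish on $B_{N/2}$ and equal $1$ outside $B_{N/2+1}$. For $s=\pm1$ put
\[
Y_s=\zeta(X_s-X),\qquad\phi^{(s)}=X_s+Z_s-Y_s .
\]
Then $(\xi_s,Z_s-Y_s)$ is a causal pair, and $\phi^{(s)}=\phi$ outside $\overline B_{N/2+1}$.

The noises $\xi_s$ and $\xi$ agree outside $B_{N/4}$. So by \eqref{eq-g}, the Gaussian variables $Y_s(z)$ and $\nabla Y_s(z)$ have standard deviation at most $C\me^{-|z|/8}1_{|z|\ge N/2}$. Also $\E\|Z_s\|_{H^1}^2\le CH(\nu|\mu_0)\le CN^2$. Thus subtracting $Y_s$ changes $\E\|Z_s\|_{H^1}^2$ by $O(\me^{-cN})$. It changes $\E U_\chi$ by the expectations of terms $\ank{\wick{X_s^j},\chi Z^kY_s^l}$ with $l\ge1$ and $k\le2n-1$. These are also $O(\me^{-cN})$, by lemma \ref{lem-prod} with the larger exponent in (iii), H\"older's inequality and proposition \ref{prop-univ}.

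Let $\nu_{\pm}$ be the laws of $\phi^{(\pm1)}$. Lemmas \ref{lem-comp} and \ref{lem-W} now give
\[
H(\nu_+|\nu)+H(\nu_-|\nu)\le C/\log N .
\]
By Pinsker's inequality, $\nu_+$ is within $C(\log N)^{-1/2}$ of $\nu$ in total variation. Let $f\in C_c^\infty(B_R)$ and $f_a=f(\cdot-(0,a))$. Then $f_a=f\circ\Phi_1^{-1}$, and
\[
\phi^{(1)}(f_a)-\phi(f)=A_1^1(f)-A^1_0(f),
\]
which is $O(1/\log N)$ in $L^2$. Hence $|\nu(\me^{i\phi(f_a)})-\nu(\me^{i\phi(f)})|\le C_f(\log N)^{-1/2}$. By corollary \ref{cor-temp} (i), the same holds for any Gibbs measure. Let $N\to\infty$.
\end{proof}

\section{Gibbs Measure = Optimal Shift}\label{sec-opt}

\subsection{Existence of the Minimiser}

\begin{deef}\label{def-stat}
A \textsf{stationary pair} is a causal pair whose law is invariant under the translations of $\R^2$ and for which $e_Z([0,1]^2)<\infty$. Its \textsf{cost} is $\cE(Z)=\cE_\chi(Z)/\int\chi$, which does not depend on $\chi$. A \textsf{minimiser} is a stationary pair of least cost, among all stationary pairs on all probability spaces.
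\end{deef}

\begin{proof}[Proof of theorem \ref{thm-var} (ii)]
Let $\mu$ be a Gibbs measure. Choose $\nu_N\in\N(B_{2N})$ within $1/N$ of $\mu$ on $\F_{B_{2N}}$, with optimal pair $(\xi,Z_N)$. Let $S_N=[-N,N]^2$ and $\chi_N=1_{S_N}*\eta$.

Let $Z'$ come from any stationary pair, and join it to $Z_N$ by lemma \ref{lem-join}. Let $\zeta$ be a cutoff equal to $1$ on $S_{N-3}$ and supported in $S_{N-2}$. Apply lemma \ref{lem-comp} to $(1-\zeta)Z_N+\zeta Z'$. Each of the $O(N)$ unit squares near $\partial S_N$ contributes a bounded amount, by proposition \ref{prop-univ} and lemma \ref{lem-prod}. Therefore
\begin{equation}\label{eq-upper}
\cE_{\chi_N}(Z_N)\le4N^2\cE(Z')+O(N),
\end{equation}
where the error constant depends on $Z'$ but not on $N$.

Translate $(\xi,Z_N)$ by an independent uniform point of $S_N$, which we adjoin to the filtration. This gives a causal pair $(\tilde\xi_N,\tilde Z_N)$ with $\cE_\eta(\tilde Z_N)=\cE_{\chi_N}(Z_N)/4N^2$. On every fixed unit square, $e_{\tilde Z_N}\le C$ for $N$ large. By Rellich's theorem the laws of $\tilde Z_N$ are tight in $L^{2n}_{\rm loc}$. Pass to a subsequence along which $\tilde Z_N$, the noise and the Wick powers of $\tilde X_N$ converge jointly in law.

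The limit $(\xi,Z)$ is causal, since independence passes to limits in law. It is stationary, since a fixed translation changes the $N$-th law by $O(1/N)$ in total variation. Also $e_Z\le C$ on unit squares, by lower semicontinuity. The law of $X+Z$ is $\mu$, because $\mu$ is translation invariant.

It remains to see that $\cE_\eta(Z)\le\liminf\cE_\eta(\tilde Z_N)$. The terms $|\nabla Z|^2$ and $Z^{2n}$ are lower semicontinuous. In the other terms of \eqref{eq-U}, the series of lemma \ref{lem-prod} (i) converges uniformly in $N$. Each of its terms converges in mean as $N\to\infty$, being bounded in $L^p$ for some $p>1$. With \eqref{eq-upper} we obtain $\cE(Z)\le\cE(Z')$.
\end{proof}

\subsection{Minimisers Do Not Cross}

\begin{proof}[Proof of theorem \ref{thm-var} (iii)]
Put $Z^\vee=\max(Z_1,Z_2)$ and $Z^\wedge=\min(Z_1,Z_2)$. They define stationary pairs. At almost every point, $(Z^\vee,\nabla Z^\vee)$ and $(Z^\wedge,\nabla Z^\wedge)$ are $(Z_1,\nabla Z_1)$ and $(Z_2,\nabla Z_2)$ in some order. Each term of \eqref{eq-U} is linear in a pointwise function of $Z$, so
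\[
\cE(Z^\vee)+\cE(Z^\wedge)=\cE(Z_1)+\cE(Z_2).
\]
Hence $Z^\vee$ is a minimiser too.

Put $w=Z^\vee-Z_2=(Z_1-Z_2)_+$. For $\epsilon>0$ let $v=(w+\epsilon)^{-1}$. This function is bounded, adapted and stationary, with square integrable gradient. For $Z=Z^\vee$ or $Z=Z_2$, the polynomial $s\mapsto\cE(Z+sv)$ is minimal at $s=0$. With expectations taken per unit area, this says
\[
\E[\nabla Z\cdot\nabla v+Zv]+\sum_{j=0}^{2n-1}\frac1{j!}\E\big[\wick{X^j}\,P^{(j+1)}(Z)\,v\big]=0 .
\]
Subtract the two equations. Put $b=wv\in[0,1]$ and
\[
q_j=\frac{P^{(j+1)}(Z^\vee)-P^{(j+1)}(Z_2)}{j!\,(Z^\vee-Z_2)},
\]
which is a polynomial of degree at most $2n-2$ in $(Z^\vee,Z_2)$. Since $\nabla w\cdot\nabla v=-|\nabla\log(w+\epsilon)|^2$, we get
\begin{equation}\label{eq-log}
\Lambda:=\E|\nabla\log(w+\epsilon)|^2=\E b+\sum_j\E\big[\wick{X^j}\,q_jb\big].
\end{equation}

The number $\Lambda$ is finite. We have $|\nabla b|\le|\nabla\log(w+\epsilon)|$ and $|\delta_hb|\le1$. Hence, on a square of side $2$,
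\[
\|\delta_hb\|_{4n}\le\|\delta_hb\|_2^{\alpha}\le C|h|^\alpha\Lambda^{\alpha/2}.
\]
Also $q_j$ is bounded in $L^{n/(n-1)}$, and $(n-1)/n+1/(4n)\le1/r$. Together with lemma \ref{lem-prod} (iii), this gives $\|\chi q_jb\|_*\le C'(1+\Lambda^{\alpha/2})$ for a fixed cutoff $\chi$. Here $C'$ depends on $Z_1,Z_2$ but not on $\epsilon$. By lemma \ref{lem-prod} (i) and \eqref{eq-log}, $\Lambda\le C'(1+\Lambda^{\alpha/2})$ with a new $C'$. So $\Lambda$ is bounded uniformly in $\epsilon$.

By Poincar\'e's inequality, for every disc $B$,
\[
\sup_{\epsilon>0}\ \E\iint_{B\times B}\Big|\log\frac{w(z)+\epsilon}{w(z')+\epsilon}\Big|^2\dd z\,\dd z'<\infty .
\]
As $\epsilon\to0$ the integrand tends to infinity wherever $w(z)>0=w(z')$. By Fatou's lemma this set is null. Thus, almost surely, either $w>0$ almost everywhere or $w=0$ almost everywhere. The same applies to $(Z_2-Z_1)_+$, and the result follows.
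\end{proof}

\subsection{Classification of Phases}

For a stationary pair, the ergodic theorem shows that the \textsf{magnetisation}
\[
m(\phi)=\lim_{R\to\infty}|B_R|^{-1}\int_{B_R}\phi*\eta
\]
exists almost surely. It is the conditional mean of $Z$ given the translation invariant events, since $m(X)=0$. It is a tail function of $\phi$, and it is unchanged by rotations and reflections.

\begin{corr}\label{cor-unique}
Let $Z_1,Z_2$ be minimisers whose magnetisations are constants $m_1,m_2$, joined as in lemma \ref{lem-join}. If $m_1=m_2$, then $Z_1=Z_2$. If $m_1>m_2$, then $Z_1>Z_2$ almost everywhere.
\end{corr}

\begin{proof}
The three alternatives of theorem \ref{thm-var} (iii) are translation invariant events. On them the conditional mean of $Z_1-Z_2$ is respectively positive, negative and zero. This conditional mean is $m_1-m_2$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm-phases} and of theorem \ref{thm-markov} (i)]
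A pure phase is the law of $X+Z$ for a minimiser, and its magnetisation is constant by tail triviality. The first two claims of theorem \ref{thm-phases} follow from corollary \ref{cor-unique}.

Now join a minimiser of constant magnetisation with itself. The two copies are conditionally independent given $\xi$, and they are equal. So $Z$ is a measurable function of $\xi$, and this function is equivariant by stationarity.

Finally, the image of a pure phase under a Euclidean motion is a pure phase with the same magnetisation, hence the same phase. Every Gibbs measure is a mixture of pure phases, so it is Euclidean invariant too.
\end{proof}

White noise is mixing under translations. Hence so is every pure phase, and in particular it is ergodic under each non-zero translation.

\section{Sewing = Markov Property}\label{sec-sew}

\subsection{Sewing Infinite Strips}

Let $\mu$ be a pure phase with magnetisation $m$, and $(\xi,Z)$ its minimiser. Put $u=LZ$. This is a stationary adapted field. By the spectral representation of stationary fields,
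\begin{equation}\label{eq-u}
\E u^2=\E[|\nabla Z|^2+Z^2].
\end{equation}
Conversely, if $u$ is stationary, adapted and square integrable, then $Z=L^{-1}u$ is adapted and satisfies \eqref{eq-u}. The slices $X_t$, $Z_t$ and $\phi_t$ are continuous in $t$, with values in $\mathcal S'(\R)$. Let $\sigma$ be the law of $\phi_0$.

The data of the unit strip are
\[
Y=\big(X_0,\ Z_0,\ \xi|_{0<t<1},\ u|_{0<t<1}\big).
\]
They determine $X$ and $Z$ on the closed strip, through the equations $LX=\xi$ and $LZ=u$. In particular they determine the boundary values $\mathrm{in}(Y)=\phi_0$ and $\mathrm{out}(Y)=\phi_1$, both of law $\sigma$.

We now sew copies of the strip by conditioning. Let $(Y^k)_{k\in\mathbb Z}$ be the stationary Markov chain in which $Y^{k+1}$, given the past, has the law of $Y$ conditioned on $\mathrm{in}(Y)=\mathrm{out}(Y^k)$. Each $Y^k$ has the law of $Y$. Place $Y^k$ on the strip $k<t<k+1$, and let $\xi',u',\phi'$ be the resulting fields on the plane. Let $\mu'$ be the law of $\phi'$. By construction:
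\begin{enumerate}[(a)]
\item the joint law of these fields is invariant under spatial translations and integer time translations;
\item $\phi'_t$ is continuous in $t$, and has law $\sigma$ for every $t$;
\item $(\phi'_t)_{t\ge0}$ and $(\phi'_t)_{t\le0}$ are conditionally independent given $\phi'_0$.
\end{enumerate}

\begin{prop}[sewing]\label{prop-sew}
We have $\mu'=\mu$.
\end{prop}

\begin{proof}
\emph{The sewn field comes from a causal pair.} For $k\le t<k+1$, let $\mathcal A'_t$ be generated by the $Y^j$ with $j<k$, the initial data of $Y^k$, and $(\xi',u')$ up to time $t$. Given $(Y^j)_{j<k}$, the variable $Y^k$ is a copy of $Y$ conditioned on a function of its initial data. Such conditioning does not affect the independence of the future noise from the past. Hence $\xi'$ is a white noise for this filtration.

On each strip $L\phi'=\xi'+u'$. Since $\phi'$ is continuous in time, this holds on the whole plane. The fields are tempered by (a). So $\phi'=X'+Z'$, where $X'=L^{-1}\xi'$ and $Z'=L^{-1}u'$.

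Let $X^k,Z^k$ be the fields determined by $Y^k$, placed on the $k$-th strip. There we have
\[
Z'_t=Z^k_t+\me^{-(t-k)\omega}(X^k_k-X'_k).
\]
Each of $X^k_k$ and $X'_k$ is Gaussian with covariance $(2\omega)^{-1}$. The last term thus has pointwise $2n$-th moment at most $C(1+|\log(t-k)|)^{n}$, which is integrable in $t$. So $Z'$ has finite $2n$-th moment per unit area.

\emph{It is a minimiser.} Translate everything in time by an independent uniform variable in $[0,1]$, adjoined to the filtration, and keep the same notation. By (a) we obtain a stationary pair. We have $\E u'^2=\E u^2$, so by \eqref{eq-u} the quadratic parts of $\cE(Z')$ and $\cE(Z)$ agree. By \eqref{eq-U}, the mean of the interaction is the limit of $\E\,\wick{P(\phi'^{\,\varepsilon}(z))}$. This depends only on the law of one time slice, so by (b) the interaction parts agree as well. Thus $\cE(Z')=\cE(Z)$.

\emph{It is in the same phase.} The measure $\sigma$ is ergodic under spatial translations. By (b), the spatial average of each slice of $\phi'$ is therefore $m$ almost surely. Hence the magnetisation of $\phi'$ is the constant $m$. Corollary \ref{cor-unique} now shows that the randomly translated field has law $\mu$. That is,
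\[
\mu=\int_0^1\theta_s\mu'\,\dd s,
\]
where $\theta_s$ is the time translation. Each $\theta_s\mu'$ is invariant under $\theta_1$, and $\mu$ is ergodic under $\theta_1$. Therefore $\theta_s\mu'=\mu$ for almost every $s$, and so $\mu'=\mu$.
\end{proof}

\subsection{The Transfer Operator}

\begin{proof}[Proof of theorem \ref{thm-markov} (ii) and (iii)]
For a pure phase, (ii) is proposition \ref{prop-sew} together with (c). A general Gibbs measure is a mixture of pure phases, which are labelled by $m$. The label is the spatial average of $\phi_0$, hence a function of $\phi_0$. Conditioning on $\phi_0$ therefore fixes the phase, and (ii) follows.

Let $\Theta$ be the time reflection. It preserves $\mu$ and fixes $\phi_0$. If $F$ is a square integrable function of $(\phi_t)_{t\ge0}$, then by (ii)
\[
\E[\overline{\Theta F}\,F]=\E\big|\E[F\mid\phi_0]\big|^2\ge0 .
\]
This is reflection positivity. It also shows that $F\mapsto\E[F\mid\phi_0]$ identifies the Osterwalder--Schrader Hilbert space with $L^2(\sigma)$. Under this identification the time translation becomes $T_tF=\E[F(\phi_t)\mid\phi_0]$. By (ii), $T_{t+s}=T_tT_s$, and by reflection invariance $T_t$ is self-adjoint. The vacuum is the function $1$, which is cyclic for the bounded functions of $\phi_0$.

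Corollary \ref{cor-temp} (ii) and H\"older's inequality give
\[
|\E[\phi(f_1)\cdots\phi(f_k)]|\le C\,k!\prod_{i=1}^k|f_i|_\sharp .
\]
The norm $|\cdot|_\sharp$ is dominated by a Schwartz seminorm, so this is the linear growth condition of \cite{OS}. Euclidean invariance was proved above, and the Schwinger functions are symmetric. In a pure phase they cluster, by mixing and the moment bound.
\end{proof}

The identity $T_{t+s}=T_tT_s$ is Segal's composition law for infinite strips. It is the counterpart on the plane of the law proved for compact cobordisms in \cite{Lin}, with the difference that the Hilbert space $L^2(\sigma)$ now depends on the phase.

\appendix
\section{Some Recollections}\label{app}

\subsection{The F\"ollmer Drift}

A white noise on $\R^2$ is the time derivative of a cylindrical Brownian motion on $L^2(\R)$. Let $\mathbb W$ be its law. We use the following two statements \cite{Fol,FW,Leh}. Their proofs by Girsanov's theorem are the same for a cylindrical Brownian motion and for the time axis $\R$.
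\begin{enumerate}[(1)]
\item If $u$ is adapted to a filtration for which $\xi$ is a white noise, then the law of $\xi+u$ has entropy at most $\frac12\E\|u\|_{L^2}^2$ relative to $\mathbb W$.
\item Let $\rho\mathbb W$ have finite entropy, and let $\rho_t$ be its density on the past of time $t$. Under $\rho\mathbb W$ the canonical field is $\xi+u$, with $\xi$ a white noise and $u$ adapted. Moreover
\[
\log\rho_t=M_t+\tfrac12\ank{M}_t,\qquad M_t=\int_{s<t}u\,\dd\xi,\qquad\ank{M}_t=\int_{s<t}u^2,
\]
and the entropy equals $\frac12\E\|u\|_{L^2}^2$.
\end{enumerate}

\begin{proof}[Proof of proposition \ref{prop-foll}]
The map $L$ is a causal bijection with causal inverse. It sends $\mu_0$ to $\mathbb W$, and $\|LZ\|_{L^2}=\|Z\|_{H^1}$. So everything except the moment bound follows from (1) and (2), with $u=LZ$.

Suppose that $\rho$ lies in every $L^p$, $p<\infty$. Under $\rho\mathbb W$, the variable $\sup_t\rho_t$ has all moments, by Doob's and H\"older's inequalities. The process $1/\rho_t$ is a supermartingale starting from $1$, so $\inf_t\rho_t\le\lambda$ has probability at most $\lambda$. Thus $\sup_t|\log\rho_t|$ has all moments. Stop $M$ at the time $T$ when $\ank M$ reaches a given level. The Burkholder--Davis--Gundy inequality gives
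\[
\E\ank M_T^p\le C_p\,\E\sup_t|\log\rho_t|^p+C_p\,\E\ank M_T^{p/2}.
\]
This bounds $\E\ank M_T^p$ independently of the level. Let the level tend to infinity.
\end{proof}

\subsection{Wick Powers as Wiener Integrals}

Let $I_j$ be the $j$-fold Wiener integral against $\xi$. It satisfies $\E I_j(h)^2\le j!\,\|h\|_{L^2}^2$. The Wick powers of $X=g*\xi$ are
\begin{equation}\label{eq-chaos}
\wick{X^j}(f)=I_j\Big(\int f(z)\,g(z-\cdot)^{\otimes j}\,\dd z\Big).
\end{equation}
They are the $L^2$ limits of the Wick powers of either $X^\varepsilon$ or $X*\eta_\varepsilon$. In particular $U_\chi$ is covariant under Euclidean motions. If $O$ is a real unitary operator on $L^2(\R^2)$, the Wiener integral of $h$ against the noise $f\mapsto\xi(Of)$ is $I_j(O^{\otimes j}h)$. See \cite{Jan,Sim}.

\end{document}
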